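\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathbf}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\wti}{\widetilde}
\newcommand{\bg}{\bar g}
\newcommand{\bd}{\partial}
\newcommand{\Vol}{\mathrm{Vol}}
\DeclareMathOperator{\tr}{tr}

\title{Local rigidity of the volume spectrum on $RP^4$ and $RP^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the round metrics on $RP^4$ and $RP^6$ are locally determined by their volume spectra, and in fact by the volume and the first two widths. We also show that for every even $n\geq 4$, the round $RP^n$ has no nontrivial real-analytic deformation preserving the volume spectrum.
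\end{abstract}

\maketitle

\section{Introduction}

The \emph{volume spectrum} $\{\omega_p(M,g)\}_{p\geq1}$ of a closed Riemannian manifold is a sequence of min-max values of the area functional, introduced by Gromov \cite{Gro}. On surfaces, it may or may not determine the metric. Building on the work of Chodosh and Mantoulidis \cite{CM}, Marx-Kuo \cite{MK} showed that Zoll deformations of the round $S^2$ preserve it. On the other hand, Ambrozio, Marques, and Neves \cite{AMN} proved that it determines the round $RP^2$ (see also \cite{Mar}).

In dimension $3$, the equality of certain area widths characterizes the surface Zoll metrics on $S^3$ \cite{AMN} and on $RP^3$ (Wang \cite{Wan}, Martins \cite{Mar}). However, to our knowledge, no closed manifold of dimension at least $3$ was known to be determined by its volume spectrum, even among nearby metrics. The closest result is due to Marques, Neves, and Sun \cite{MNS}: a flat torus is locally determined by the volume spectra of \emph{all its finite covers}.

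Our main result gives such examples. Let $\bg$ be the metric of constant curvature one on $RP^n$.

\begin{theorem}\label{Thm: main}
Let $n\in\{4,6\}$. There is a neighborhood $\mc U$ of $\bg$ in the smooth topology so that if $g\in\mc U$ satisfies
\[\Vol(RP^n,g)=\Vol(RP^n,\bg),\qquad \omega_1(g)\geq\omega_1(\bg),\qquad \omega_2(g)\geq\omega_2(\bg),\]
then $g$ is isometric to $\bg$.
\end{theorem}

By the Weyl law of Liokumovich, Marques, and Neves \cite{LMN}, the volume spectrum determines the volume. Hence we obtain:

\begin{corollary}\label{Cor: main}
For $n\in\{4,6\}$, every $g\in\mc U$ with the same volume spectrum as $\bg$ is isometric to $\bg$.
\end{corollary}

\begin{remark}
Theorem \ref{Thm: main} is a sharp inequality: near $\bg$, every non-round metric of the same volume has a strictly smaller first or second width. In contrast, Ambrozio and Montezuma \cite{AM} showed that Berger deformations increase the volume-normalized (Simon--Smith) width of the round $S^3$.
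\end{remark}

Our second result holds in all even dimensions.

\begin{theorem}\label{Thm: deformation}
Let $n\geq4$ be even, and let $\{g_t\}_{|t|<1}$ be a smooth family of metrics on $RP^n$ with $g_0=\bg$, along which the volume and $\omega_1$ are constant. Then for every $r\in\mb N$, there is a smooth family of diffeomorphisms $\psi_t$ with $\psi_t^*g_t=\bg+O(t^r)$. If $t\mapsto g_t$ is also real-analytic as a curve of $C^2$ metrics, then every $g_t$ is isometric to $\bg$.
\end{theorem}

The first width of $RP^n$ is the area of a Clifford hypersurface \cite{RL}. Integrating a symmetric $2$-tensor over all its rotations defines a Radon-type transform. We show by a $2$-adic argument that for even $n$, its kernel consists of the Lie derivatives of $\bg$. This gives Theorem \ref{Thm: deformation}. It does not give Theorem \ref{Thm: main}, because the multipliers of the transform are values of Jacobi polynomials at a fixed point, for which we have no polynomial lower bound.

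The key observation is that $\omega_2$ supplies the missing estimate, although we know neither its value nor the hypersurfaces realizing it. We bound $\omega_2(g)$ from above in terms of the transforms of finitely many minimal hypersurfaces of index two (Proposition \ref{Prop: second width}). We then show that on transverse traceless tensors of high frequency, these transforms have polynomial lower bounds (Proposition \ref{Prop: elliptic}).

The passage from a one-sided bound on a transform to local rigidity, through an $L^1$ estimate and interpolation, follows Marques--Neves--Sun \cite{MNS} and the earlier work of Guillarmou--Lefeuvre \cite{GL} on the marked length spectrum. Averaging over rotations in a conformal class goes back to Pu, and was applied to widths in \cite{AM}. Our deformation of sweepouts adapts the proof of the index bound of Marques--Neves \cite{MN16}.

We do not prove global rigidity. In odd dimensions the Clifford transform has a larger kernel, and for $n\geq8$ the hypersurfaces realizing $\omega_2$ may be singular. The analogue of Corollary \ref{Cor: main} remains open in these cases.

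\section{Preliminaries}

Throughout, $n\geq4$ is even, $m:=n-1$, and $M:=RP^n$. Geometric quantities refer to $\bg$ unless a metric is indicated, and tensors on $M$ are identified with antipodally invariant tensors on $S^n$. We use the following notation:
\begin{itemize}
\item $G:=SO(n+1)$, with its Haar probability measure $dR$;
\item $\mc Z$: the space of mod $2$ boundaries $T=\bd\Omega$ of sets of finite perimeter in $M$;
\item $|T|$: the varifold of $T$. The $\mf F$-topology on $\mc Z$ is that of simultaneous flat and varifold convergence;
\item $\mf M_g(V)$: the $g$-area of a cycle, hypersurface, or $m$-varifold $V$, and $\mf M:=\mf M_{\bg}$;
\item $V(h):=\frac12\int\tr_Sh\,dV(x,S)$ for a symmetric $2$-tensor $h$;
\item $F_Vh(R):=(RV)(h)=V(R^*h)$ for $R\in G$, the \emph{transform} of $h$ over $V$.
\end{itemize}
Varifolds for different metrics are identified through the ratio of the area elements. For $\|h\|_{C^0}$ small, expanding the area element gives
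\begin{equation}\label{Eq: expansion}
\mf M_{\bg+h}(V)\leq \mf M(V)+V(h)+C\|h\|_{C^0}^2\,\mf M(V).
\end{equation}
If $V$ is stationary, then $V(\mc L_X\bg)=0$ for every vector field $X$.

\subsection{Widths}
We refer to \cite[\S2, \S5]{MN21} for the following facts. With the flat topology, $\mc Z$ is weakly homotopy equivalent to $RP^\infty$. The generator $\lambda\in H^1(\mc Z;\mb Z_2)$ is the class of the double cover $\Omega\mapsto\bd\Omega$. A \emph{$p$-sweepout} is an $\mf F$-continuous map $\Phi:X\to\mc Z$ from a finite complex with $\Phi^*\lambda^p\neq0$, and
\[\omega_p(g):=\inf\{\max\nolimits_X\mf M_g\circ\Phi:\ \Phi\text{ is a $p$-sweepout}\}.\]
By restricting to the $p$-skeleton, we may assume $\dim X=p$. The function $\omega_p$ is continuous in $g$.

Let $\Pi$ be the class of $\mf F$-continuous maps that are flat homotopic to a given sweepout, and set $\mf L_g(\Pi):=\inf_{\Phi\in\Pi}\max\mf M_g\circ\Phi$. A sequence $\{\Phi_i\}\subset\Pi$ is \emph{minimizing} if $\limsup_i\max\mf M_g\circ\Phi_i=\mf L_g(\Pi)$. Its \emph{critical set} is the compact set of subsequential limits $V=\lim|\Phi_i(x_i)|$ with $\mf M_g(V)=\mf L_g(\Pi)$. We call a varifold \emph{$g$-regular} if it is integral, $g$-stationary, and supported on a smooth closed embedded hypersurface. We use the min-max theorem of Almgren, Pitts, and Schoen--Simon in the following form.

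\begin{theorem}[{\cite[\S2]{MN21}}]\label{Thm: min-max}
If $n\leq7$ and $\mf L_g(\Pi)>0$, then the critical set of every minimizing sequence in $\Pi$ contains a $g$-regular varifold.
\end{theorem}

\subsection{Symmetric tensors}
Every smooth symmetric $2$-tensor can be written as $\mc L_X\bg+f\bg+k$, where $k$ is trace-free and divergence-free (\emph{TT} for short). The next lemma is the usual conformal version of Ebin's slice theorem.

\begin{lemma}\label{Lem: gauge}
Given $r\geq2$ and $\delta>0$, every metric $g$ in some smooth neighborhood of $\bg$ is isometric to $\bg+h$, where $h=f\bg+k$ is smooth, $k$ is TT, and $\|h\|_{C^r}<\delta$.
\end{lemma}

\begin{proof}
Let $\mc DX$ be the trace-free part of $\mc L_X\bg$. For $X\perp\ker\mc D$, let $N(X,g)$ be the divergence of the trace-free part of $(\exp X)^*g$. Then $N(X,g)\perp\ker\mc D$, and $N$ is a $C^1$ map $C^{r+1,\alpha}\times C^{r+3}\to C^{r-1,\alpha}$. Its derivative in $X$ at $(0,\bg)$ is a nonzero multiple of the elliptic operator $\mc D^*\mc D$. The implicit function theorem gives a small solution of $N(X,g)=0$, which is smooth by elliptic regularity.
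\end{proof}

For even $l\geq0$, let $\mc H_l$ be the space of spherical harmonics of degree $l$, and $\mc S_l:=\mc H_l\,\bg$. The TT tensors on $M$ form the orthogonal sum of spaces $\mc T_l$, with $l\geq2$ even. Here $\mc T_l$ is an eigenspace of $\nabla^*\nabla$ with eigenvalue $l(l+m)-2$, and is the $G$-module of highest weight $(l,2,0,\dots,0)$. This follows from Frobenius reciprocity and the branching law; see \cite{Bou} for explicit eigentensors. The modules $\mc S_l,\mc T_l$ are absolutely irreducible and pairwise inequivalent, and their dimensions are comparable to $l^m$ for $l\geq2$. If $z,w$ are complex linear forms on $\mb R^{n+1}$ whose coefficient vectors span a totally isotropic plane, then
\begin{equation}\label{Eq: highest weight}
z^l\bg\in\mc S_l\otimes\mb C,\qquad H_l:=z^{l-2}(z\,dw-w\,dz)^2\in\mc T_l\otimes\mb C.
\end{equation}

For one of these modules $E$, let $h_E$ be the component of $h$ in $E$, and let $\|V\|_E$ be the norm of the functional $V(\cdot)$ on $(E,L^2)$.

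\begin{lemma}\label{Lem: Schur}
Let $h=f\bg+k$ be smooth with $k$ TT. Then $\int_GF_Vh\,dR=V(h_{\mc S_0})$, and for every $E$,
\[\|V\|_E\,\|h_E\|_{L^2}\leq\dim E\cdot\|F_Vh\|_{L^1(G)}.\]
\end{lemma}

\begin{proof}
Let $v_E\in E$ represent $V$ on $E$, so that $F_Vh(R)=\sum_E\langle R^*h_E,v_E\rangle$. The Schur orthogonality relations give the first statement and the identity
\[\int_GF_Vh(R)\,\langle R^*h_E,v_E\rangle\,dR=\frac{\|h_E\|^2\|v_E\|^2}{\dim E}.\]
The left side is at most $\|F_Vh\|_{L^1}\|h_E\|\|v_E\|$.
\end{proof}

\section{The first width and the Clifford transform}

Given $m_1,m_2\geq1$ with $m_1+m_2=m$, consider
\[\mc C_\theta:=\{(\cos\theta\,u,\sin\theta\,v):u\in S^{m_1},\ v\in S^{m_2}\}/\pm,\qquad 0\leq\theta\leq\pi/2.\]
Its area is proportional to $\cos^{m_1}\theta\,\sin^{m_2}\theta$. This has a unique, nondegenerate maximum at the angle $\theta_0$ with $\cos^2\theta_0=m_1/m$, and $\mc C_{\theta_0}$ is a \emph{minimal Clifford hypersurface}. By Ram\'irez Luna \cite{RL}, $\omega_1(\bg)$ is the least area of a minimal Clifford hypersurface. We fix $m_1,m_2$ accordingly, and write $\mc C:=\mc C_{\theta_0}$ and $W_1:=\omega_1(\bg)=\mf M(\mc C)$. Thus
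\begin{equation}\label{Eq: Clifford peak}
\mf M(\mc C_\theta)\leq W_1-c(\theta-\theta_0)^2.
\end{equation}

\subsection{Injectivity of the transform}

\begin{proposition}\label{Prop: injective}
We have $\|\mc C\|_E>0$ for every $E=\mc S_l$ and every $E=\mc T_l$.
\end{proposition}

\begin{proof}
Since $m$ is odd, we may assume that $m_1$ is odd and $m_2$ is even. Write $l=2j$, $\alpha=(m_1+1)/2$, $\beta=(m_2+1)/2$, and $(\alpha)_a=\alpha(\alpha+1)\cdots(\alpha+a-1)$. Set
\[Q_j(\alpha,\beta):=\sum_{a+b=j}\frac{m_1^a\,(-m_2)^b}{a!\,b!\,(\alpha)_a(\beta)_b}.\]
In \eqref{Eq: highest weight}, take $z=x_1+ix_1'$ and $w=x_2+ix_2'$, where $(x,x')\in\mb R^{m_1+1}\times\mb R^{m_2+1}$. The unit normal of $\mc C$ is $\nu=(-\sin\theta_0\,u,\cos\theta_0\,v)$, so along $\mc C$,
\[z=\cos\theta_0\,u_1+i\sin\theta_0\,v_1,\qquad H_l(\nu,\nu)=-z^{l-2}(u_1v_2-u_2v_1)^2.\]
The averages of $u_1^{2a}$ and $u_1^{2a}u_2^2$ over $S^{m_1}$ are $(\frac12)_a/(\alpha)_a$ and $\frac12(\frac12)_a/(\alpha)_{a+1}$, and similarly for $v$. Expand the powers of $z$ and use $(\frac12)_a=(2a)!/(4^aa!)$. The averages of $z^l$ and $H_l(\nu,\nu)$ over $\mc C$ are then
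\[\frac{(2j)!}{(4m)^j}\,Q_j(\alpha,\beta)\qquad\text{and}\qquad-\frac{j\,(2j-2)!}{2\alpha\beta\,(4m)^{j-1}}\,Q_{j-1}(\alpha+1,\beta+1).\]
Since $\mc C(H_l)=-\frac12\int_{\mc C}H_l(\nu,\nu)$, it suffices to show that $Q_j(\alpha,\beta)\neq0$ whenever $\alpha$ is a positive integer and $2\beta$ is a positive odd integer.

Let $\mathrm v$ be the $2$-adic valuation. Since $\mathrm v((\beta)_b)=-b$, the term of $Q_j$ with index $(a,b)$ has valuation
\[-\mathrm v\big(a!\,(\alpha)_a\big)+b\,\mathrm v(m_2)+b-\mathrm v(b!).\]
The integer $a!(\alpha)_a$ divides $j!(\alpha)_j$, and $b>\mathrm v(b!)$ for $b\geq1$. Hence the term with $b=0$ has strictly smaller valuation than all the others, and $Q_j\neq0$.
\end{proof}

\subsection{Upper bounds for the first width}

\begin{proposition}\label{Prop: first width}
For $\|h\|_{C^1}$ small, $\omega_1(\bg+h)\leq W_1+\min_GF_{\mc C}h+C\|h\|_{C^1}^2$.
\end{proposition}

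\begin{proof}
For each $R\in G$, the family $\theta\mapsto R\mc C_\theta$ is a $1$-sweepout. By \eqref{Eq: expansion} and \eqref{Eq: Clifford peak},
\[\mf M_{\bg+h}(R\mc C_\theta)\leq W_1-c(\theta-\theta_0)^2+F_{\mc C}h(R)+C|\theta-\theta_0|\,\|h\|_{C^1}+C\|h\|_{C^0}^2.\]
Maximize in $\theta$, and then minimize in $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: deformation}]
Suppose that, after pulling back by a smooth family of diffeomorphisms, $g_t=\bg+t^rh+O(t^{r+1})$ for some $r\geq1$. Write $h=\mc L_X\bg+f\bg+k$. Since the volume is constant, $\int_Mf=0$, so $F_{\mc C}h=F_{\mc C}(f\bg+k)$ has mean zero. Letting $t\downarrow0$ in Proposition \ref{Prop: first width} gives $F_{\mc C}h\geq0$. Hence $F_{\mc C}h=0$, and $f\bg+k=0$ by Lemma \ref{Lem: Schur} and Proposition \ref{Prop: injective}. Pulling back by the time-$t^r$ flow of $-X$, we obtain $g_t=\bg+O(t^{r+1})$. The first statement follows by induction.

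Consider now the squared $L^2(g_t)$-norm of the difference between the curvature tensor of $g_t$ and the algebraic curvature tensor of constant curvature one for $g_t$. It is invariant under diffeomorphisms, so it vanishes to infinite order at $t=0$. In the analytic case it vanishes identically. Then $g_t$ has constant curvature one and is isometric to $\bg$.
\end{proof}

The high frequencies of the conformal part are controlled by a second-order estimate. Let $f_{\leq l}$ denote the projection of $f$ to $\mc H_0\oplus\dots\oplus\mc H_l$.

\begin{proposition}\label{Prop: conformal}
There exist $l_0$ and $C$ with the following property. Let $h=f\bg+k$ with $k$ TT and $\|h\|_{C^2}$ small. If $g=\bg+h$ has the same volume as $\bg$ and $\omega_1(g)\geq W_1$, then
\[\|f\|_{L^2}^2\leq C\big(\|f_{\leq l_0}\|_{L^2}^2+\|h\|_{C^1}^4+\|k\|_{C^1}\|h\|_{C^1}\big).\]
\end{proposition}

\begin{proof}
Set $\rho:=(1+f)^{m/2}-1$ and $\mc E:=\|k\|_{C^1}\|h\|_{C^1}$. Since $\tr k=0$, the volume element of $g$ is $(1+\rho)^{n/m}+O(\mc E)$. By the strict convexity of $t\mapsto t^{n/m}$, the volume constraint gives
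\begin{equation}\label{Eq: Jensen}
\int_M\rho\leq-c\|\rho\|_{L^2}^2+C\mc E.
\end{equation}

The area element of $g$ on a hyperplane $S$ is $1+\rho+\frac12\tr_Sk+O(\mc E)$. Since $\mc C$ is minimal, the derivative of $\theta\mapsto\int_{R\mc C_\theta}\rho$ at $\theta_0$ is $J(R):=\int_{R\mc C}\bd_\nu\rho$. Its second derivative is $O(\|\rho\|_{C^2})$, which is absorbed by \eqref{Eq: Clifford peak}. Arguing as in Proposition \ref{Prop: first width}, we obtain for every $R$
\[W_1\leq\omega_1(g)\leq W_1+\int_{R\mc C}\rho+F_{\mc C}k(R)+CJ(R)^2+C\mc E.\]
Averaging over $G$ and using \eqref{Eq: Jensen},
\begin{equation}\label{Eq: averaged}
\|\rho\|_{L^2}^2\leq C\int_GJ^2\,dR+C\mc E.
\end{equation}

Let $N_l$ be the norm of the functional $\phi\mapsto\int_{\mc C}\bd_\nu\phi$ on $\mc H_l$. By Schur orthogonality, $\int_GJ^2=\sum_lN_l^2\|\rho_l\|_{L^2}^2/\dim\mc H_l$, where $\rho_l$ is the component of $\rho$ in $\mc H_l$. We claim that $N_l\leq Cl$. After averaging over $SO(m_1+1)\times SO(m_2+1)$, we may assume $\phi=\phi(\theta)$. Then
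\[\phi''+(m_2\cot\theta-m_1\tan\theta)\phi'+\mu\phi=0,\qquad\mu=l(l+m).\]
By Gronwall's inequality, $(\phi')^2+\mu\phi^2$ changes by a bounded factor on a fixed interval around $\theta_0$. Hence
\[\phi'(\theta_0)^2\leq C\int_M(|\nabla\phi|^2+\mu\phi^2)=2C\mu\|\phi\|_{L^2}^2,\]
which proves the claim.

Since $m\geq3$, we have $N_l^2/\dim\mc H_l\to0$. So for a suitable $l_0$, the terms with $l>l_0$ are absorbed in \eqref{Eq: averaged}, and $\|\rho\|_{L^2}^2\leq C\|\rho_{\leq l_0}\|_{L^2}^2+C\mc E$. The result follows since $\rho=\frac m2f+O(f^2)$.
\end{proof}

\section{The second width}

From now on $n\in\{4,6\}$, and $W_2:=\omega_2(\bg)$. In this section we prove the following analogue of Proposition \ref{Prop: first width}.

\begin{proposition}\label{Prop: second width}
There are finitely many connected two-sided closed embedded minimal hypersurfaces $\Sigma_1,\dots,\Sigma_N$ of area $W_2$ and Morse index two, with $N\geq1$, so that for every $g=\bg+h$ in a smooth neighborhood of $\bg$,
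\[\omega_2(g)\leq W_2+\max_{1\leq j\leq N}\min_GF_{\Sigma_j}h+C\|h\|_{C^1}^2.\]
\end{proposition}

\subsection{Minimal hypersurfaces of small area}

\begin{lemma}\label{Lem: upper bound}
We have $W_2<2\,\mf M(RP^m)$. Moreover, every minimal Clifford hypersurface of area at most $W_2$ is congruent to $\mc C$.
\end{lemma}

\begin{proof}
For $a\in S^2\subset\mb R\times\mb C$, the quadratic form $q_a(x,y):=\langle a,(|x|^2-|y|^2,2x\bar y)\rangle$ on $\mb C^2$ has eigenvalues $1,1,-1,-1$, and $q_{-a}=-q_a$. Regard $q_a$ as a form on $\mb R^5=\mb C^2\oplus\mb R$. The cycles $\bd\{q_a>0\}$, $[a]\in RP^2$, form a $2$-sweepout of $RP^4$ by congruent suspensions of Clifford tori. Thus $W_2\leq\frac\pi2\mf M(RP^3)$. All minimal Clifford hypersurfaces of $RP^4$ are congruent, so this settles the case $n=4$.

For $n=6$, let $Y$ be the set of symmetric $3\times3$ matrices with eigenvalues $1,0,-1$. It is the zero set of the odd function $\det$ on a round $4$-sphere of trace-free matrices. The class of the antipodal double cover vanishes on the complement of $Y/\pm$ in $RP^4$, so its cube is nonzero on $Y/\pm$. Let $X$ be the $2$-skeleton of $Y/\pm$ and $\wti X\subset Y$ its preimage. Since $\dim X=2$, there is an odd map $a:\wti X\to S^2$. The forms $q_{a(B)}\oplus B$ on $\mb C^2\oplus\mb R^3$, $B\in\wti X$, define a $2$-sweepout of $RP^6$ by congruent suspensions of the minimal $S^2\times S^2$. Thus $W_2\leq\frac32\mf M(RP^5)$. There are two congruence classes of minimal Clifford hypersurfaces in $RP^6$, and the one of type $S^1\times S^4$ has area $\frac{256}{75\sqrt5}\mf M(RP^5)>\frac32\mf M(RP^5)$.
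\end{proof}

For $W\in\{W_1,W_2\}$, we therefore have $\mf M(RP^m)<W<2\,\mf M(RP^m)$. Let $\mc K_W$ be the set of varifolds of mass $W$ that are limits of $g_i$-regular varifolds for some sequence $g_i\to\bg$ in the smooth topology. It is a compact set of stationary integral varifolds, and it contains all $\bg$-regular varifolds of mass $W$.

Given vector fields $Y_1,\dots,Y_q$ on $M$, let $\varphi_y$ be the time-one flow of $\sum y_iY_i$. A stationary varifold $V$ has \emph{index at least $q$} if the $Y_i$ can be chosen so that $y\mapsto\mf M(\varphi_yV)$ has negative definite Hessian at $0$.

\begin{lemma}\label{Lem: structure}
Every $V\in\mc K_W$ either has index at least $3$, or is a connected two-sided smooth embedded minimal hypersurface with multiplicity one and Morse index $1$ or $2$. If the Morse index is $1$, then $V$ is congruent to $\mc C$.
\end{lemma}

\begin{proof}
Suppose $V$ does not have index at least $3$. The monotonicity formula, applied to the cone over the lift of $V$ to $S^n$, shows that the density of $V$ is at most $W/\mf M(RP^m)<2$ everywhere.

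We first exclude points near which $V$ consists of three or more $C^{1,\alpha}$ sheets meeting along a common boundary. By the density bound, there would be exactly three sheets, each of multiplicity one. A small loop around the junction would meet $V$ transversally in exactly three regular points. By Allard's theorem and the Hausdorff convergence of the supports, the same would hold for the closed hypersurfaces approximating $V$. This is impossible for a contractible loop.

Next, every point has a punctured neighborhood in which the regular part of $V$ is stable. Otherwise, we would find three negative variations with disjoint supports. A cutoff argument removes the puncture. By Wickramasekera \cite[Theorem 18.1]{Wic}, a stationary integral varifold of codimension one and dimension at most $6$ is smooth if its regular part is locally stable and it has no such junctions. Each component has area at least $\mf M(RP^m)$. Hence $V$ is a connected hypersurface $\Sigma$ with multiplicity one, and it is not totally geodesic.

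The lift of $\Sigma$ to $S^n$ is connected by Frankel's theorem. If $\Sigma$ is one-sided, the unit normal of the lift satisfies $\nu(-x)=\nu(x)$. The fields $\langle a,x\rangle\nu$, $a\in\mb R^{n+1}$, then descend to $M$. Their second variation is $-\int_\Sigma|A|^2\langle a,x\rangle^2$, which is negative for $a\neq0$. So the index is at least $n+1$ (cf. Chen \cite{Che}), a contradiction.

Thus $\Sigma$ is two-sided, and it is unstable because the Ricci curvature is positive. By do Carmo--Ritor\'e--Ros \cite{dCRR}, a two-sided embedded minimal hypersurface of index one in $RP^n$ is a minimal Clifford hypersurface. We conclude by Lemma \ref{Lem: upper bound}.
\end{proof}

\subsection{Deformations of sweepouts}
The next lemma is a form of Pitts' interpolation \cite{Pit}.

\begin{lemma}\label{Lem: sliding}
Let $\Sigma$ be a connected smooth closed hypersurface, $\{\varphi_y\}_{|y|\leq1}$ a smooth family of diffeomorphisms, and $\epsilon>0$. There is a varifold neighborhood $U$ of $\Sigma$ so that every $T\in\mc Z$ with $|T|\in U$ is joined by an $\mf F$-continuous path $\{T^s\}_{s\in[0,1]}$ in $\mc Z$ to a cycle $T^1\in\{0,\Sigma\}$, with
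\[\mf M(\varphi_yT^s)\leq\mf M(\varphi_y\Sigma)+\epsilon\qquad\text{for all }s,y.\]
\end{lemma}

\begin{proof}
It suffices to construct the paths along a subsequence of any sequence $T_i=\bd\Omega_i$ with $|T_i|\to|\Sigma|$. We may assume $\Omega_i\to\Omega$ in $L^1$. By the constancy theorem, $\bd\Omega\in\{0,\Sigma\}$.

Cover $M$ by balls $B_1,\dots,B_J$ with distinct centers and radii at most $r$. Choose the centers so that no small sphere around them has positive measure for $\Sigma$ or for any $T_i$; this excludes only countably many points. By the coarea formula, we can choose the radii and a subsequence so that the area of $(\Omega_i\triangle\Omega)\cap\bd B_a$ tends to $0$ for each $a$.

Let $E$ increase from $\emptyset$ to $M$ through the sets $D_a\cup B$. Here $D_a:=B_1\cup\dots\cup B_{a-1}$, and $B\subset B_a$ is a growing concentric ball. Consider the cycles
\[T_i^E:=\bd\big((\Omega\cap E)\cup(\Omega_i\setminus E)\big),\]
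which join $T_i$ to $\bd\Omega$. Each consists of the part of $\bd\Omega$ in $E$, the part of $T_i$ outside $\overline E$, and $(\Omega_i\triangle\Omega)\cap\bd E$. By the choice of the centers, the traces of $\Omega$ and $\Omega_i$ on $\bd B$ vary continuously in $L^1$ with the radius. Hence the path is $\mf F$-continuous. Moreover,
\[|T_i^E|\leq|\Sigma|\llcorner(D_a\cup B_a)+|T_i|\llcorner(M\setminus\overline{D_a})+Z,\qquad\mf M(Z)\leq Cr^m+o(1).\]
The middle term converges to $|\Sigma|\llcorner(M\setminus\overline{D_a})$, and $\mf M(\Sigma\cap B_a)\leq Cr^m$. Therefore $\mf M(\varphi_yT_i^E)\leq\mf M(\varphi_y\Sigma)+Cr^m+o(1)$ uniformly in $E$ and $y$, with $C$ independent of $r$. Take $r$ small and then $i$ large.
\end{proof}

Let $V\in\mc K_W$ have index at least $q\in\{2,3\}$, with associated diffeomorphisms $\varphi_y$. After scaling the vector fields, we can find $c>0$ and open varifold neighborhoods $U'\Subset U$ of $V$ so that
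\begin{equation}\label{Eq: concave}
D_y^2\,\mf M_g(\varphi_yV')\leq-2c\,\mathrm{Id}\qquad\text{for }|y|\leq1,\ V'\in U,\text{ and $g$ near $\bg$}.
\end{equation}
In particular, $\mf M(\varphi_yV)\leq W-c|y|^2$. If $V=|\Sigma|$ is smooth, we also take $U$ as in Lemma \ref{Lem: sliding} with $\epsilon=c/2$. We call these data a \emph{$q$-chart} at $V$.

In the smooth case, the computation in Proposition \ref{Prop: first width} applies to the family $R\varphi_y\Sigma$. If $g=\bg+h$ and $R$ minimizes $F_\Sigma h$, it gives
\begin{equation}\label{Eq: peak}
\max_{|y|\leq1}\mf M_g(R\varphi_y\Sigma)\leq B_\Sigma(g):=W+\min_GF_\Sigma h+C_\Sigma\|h\|_{C^1}^2.
\end{equation}

\begin{lemma}\label{Lem: push}
Given a $q$-chart at $V$, the following holds for all $g$ near $\bg$. Let $\Pi$ be a homotopy class of sweepouts whose domain $X$ has dimension $p\leq2$, and suppose $L:=\mf L_g(\Pi)>W-c/4$. Assume that either
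\begin{itemize}
\item[(i)] $q>p$; or
\item[(ii)] $q=p=2$, $V=|\Sigma|$ is smooth, and $L>B_\Sigma(g)$.
\end{itemize}
Then for every minimizing sequence $\{\Phi_i\}\subset\Pi$, there is another one whose critical set is contained in that of $\{\Phi_i\}$ and is disjoint from $U'$.
\end{lemma}

\begin{proof}
Let $\chi$ be a continuous function on varifolds with values in $[0,1]$, supported in $U$ and equal to $1$ on $U'$. Fix $i$, and write $\Phi=\Phi_i$ and $\tau=1/i$. Define continuous maps on $X$ by
\[s(x):=\chi(|\Phi(x)|),\qquad a(x):=\nabla_y\mf M_g(\varphi_y\Phi(x))|_{y=0}\in\mb R^q.\]
Triangulate $X$ so finely that $a$ oscillates by at most $\tau$ on each simplex, and each simplex meeting $\{s>0\}$ is mapped into $U$.

\medskip\noindent{\bf Step 1.} {\it Choice of directions.}
We construct a map $e$ into $S^{q-1}$ on the $d$-skeleton with $a\cdot e\leq2d\tau$, for $d\leq\min\{p,q-1\}$. This is clear on the vertices. Given a $d$-simplex $\sigma$ with $d\geq1$ and a point $x_\sigma\in\sigma$, the inductive hypothesis shows that $e(\bd\sigma)$ lies in
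\[\{e\in S^{q-1}:a(x_\sigma)\cdot e\leq(2d-1)\tau\}.\]
This set is the whole sphere or a spherical cap, hence $(q-2)$-connected. So $e$ extends over $\sigma$ with values in it, and the extension satisfies $a\cdot e\leq2d\tau$.

Wherever $e$ is defined, set $\Phi'(x):=\varphi_{s(x)e(x)}\Phi(x)$. In case (i), this defines $\Phi'$ on all of $X$. By \eqref{Eq: concave}, if $|\Phi(x)|\in U$ and $e$ is a unit vector with $a(x)\cdot e\leq4\tau$, then
\begin{equation}\label{Eq: drop}
\mf M_g(\varphi_{te}\Phi(x))\leq\mf M_g(\Phi(x))+4\tau-ct^2,\qquad0\leq t\leq1.
\end{equation}

\medskip\noindent{\bf Step 2.} {\it Filling the $2$-simplices in case} (ii).
On a $2$-simplex where $s\equiv0$, we keep $\Phi$. Let $\sigma$ be any other $2$-simplex, with barycenter $b$, and let $T:=\Phi(b)$. Note that $a(x)\cdot e(u)\leq3\tau$ for all $x\in\sigma$ and $u\in\bd\sigma$. Let $T^t$ be the path from $T$ to $T^1$ given by Lemma \ref{Lem: sliding}. Let $R_t$ be a path in $G$ from the identity to the rotation $R$ in \eqref{Eq: peak}. We contract the loop $\Phi'|_{\bd\sigma}$, parameterized by $u\in\bd\sigma$, through the following consecutive families of loops:
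\begin{itemize}
\item[(1)] $\varphi_{s(x)e(u)}\Phi(x)$, as $x$ moves radially from $u$ to $b$;
\item[(2)] $\varphi_{te(u)}T$, as $t$ increases from $s(b)$ to $1$;
\item[(3)] $\varphi_{e(u)}T^t$, as $t$ increases from $0$ to $1$;
\item[(4)] $R_t\varphi_{e(u)}T^1$, as $t$ increases from $0$ to $1$;
\item[(5)] $R\varphi_{te(u)}T^1$, as $t$ decreases from $1$ to $0$.
\end{itemize}
This extends $\Phi'$ over $\sigma$ continuously in the $\mf F$-topology. The cycles in (3) and (4) have $\bg$-mass at most $W-c/2$, hence $g$-mass at most $W-c/4$ for $g$ near $\bg$. The cycles in (5) have $g$-mass at most $B_\Sigma(g)$, or are zero. So in (3)--(5), the $g$-mass is bounded by a constant less than $L$ that does not depend on $i$.

\medskip\noindent{\bf Step 3.} {\it The new critical set.}
The maps $\Phi'_i$ and $\Phi_i$ are homotopic on the $1$-skeleton. Since $\mc Z$ is weakly equivalent to $RP^\infty$, we have $\Phi_i'\in\Pi$.

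Apart from (3)--(5), every value of $\Phi_i'$ has the form $\varphi_{te}\Phi_i(x)$ with $t\geq s(x)$, where either $t=0$ or \eqref{Eq: drop} applies. Hence $\{\Phi_i'\}$ is minimizing. If the $g$-masses of such values tend to $L$, then \eqref{Eq: drop} forces $t\to0$, and so $s(x)\to0$. Their limit is then also a limit of the varifolds $|\Phi_i(x)|$, and $\chi$ vanishes there.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{Lem: gap}
We have $W_1<W_2$.
\end{lemma}

\begin{proof}
Suppose $W_1=W_2=:W$, and take $2$-sweepouts $\Phi_i$ with $\max\mf M\circ\Phi_i\to W$. We use a Lusternik--Schnirelmann argument as in \cite{MN17}. Triangulate the domain finely. Let $Y_i$ be the union of the closed simplices on which no cycle bisects the volume of $M$, and let $Z_i$ be the union of the other closed simplices. On $Y_i$, the side of larger volume is a section of the double cover, so $\Phi_i^*\lambda$ vanishes on $Y_i$. Since $\Phi_i^*\lambda^2\neq0$, it does not vanish on $Z_i$. Thus $Z_i$ contains a loop on which $\Phi_i$ is a $1$-sweepout. If the triangulation is fine enough, each cycle of this loop bounds a fraction of the volume within $1/i$ of $1/2$.

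These loops form a minimizing sequence in the nontrivial class of loops, whose width is $W$. Its critical set $\mf C$ contains no rotation of $\mc C$. Otherwise $\mc C$ would bisect the volume, by the constancy theorem. But $\mc C$ bounds the fraction $(2/3)^{3/2}$ of $RP^4$, and the fraction $\frac{19}{10}(2/5)^{3/2}$ of $RP^6$.

By Lemma \ref{Lem: structure}, every element of the compact set $\mf C\cap\mc K_W$ has index at least $2$. Cover this set by the inner neighborhoods $U'$ of finitely many $2$-charts. Apply Lemma \ref{Lem: push}(i) to each of them, with $g=\bg$ and $p=1$. The resulting minimizing sequence has a critical set disjoint from $\mc K_W$, which contradicts Theorem \ref{Thm: min-max}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: second width}]
Let $W=W_2$. By Lemmas \ref{Lem: structure} and \ref{Lem: gap}, each $V\in\mc K_W$ either has index at least $3$, or is a connected two-sided smooth hypersurface of Morse index two. Take a $3$-chart in the first case and a $2$-chart in the second. Finitely many inner neighborhoods $U_j'$ cover $\mc K_W$. Let $c_j$ be the constants of these charts, and let $\Sigma_1,\dots,\Sigma_N$ be the centers of the $2$-charts among them.

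By the definition of $\mc K_W$, there exist $0<\delta<\min c_j/4$ and a smooth neighborhood of $\bg$ with the following property: for $g$ in this neighborhood, every $g$-regular varifold with $g$-mass within $\delta$ of $W$ lies in $\bigcup U_j'$. Shrink the neighborhood so that $|\omega_2(g)-W|<\delta$ and Lemma \ref{Lem: push} applies to all the charts.

Suppose that $\omega_2(g)>B_{\Sigma_j}(g)$ for every $1\leq j\leq N$. Choose a class $\Pi$ of $2$-sweepouts with $2$-dimensional domain so that $\omega_2(g)\leq\mf L_g(\Pi)<W+\delta$. Applying Lemma \ref{Lem: push} once for each chart, we obtain a minimizing sequence whose critical set avoids $\bigcup U_j'$. This contradicts Theorem \ref{Thm: min-max}. Hence $N\geq1$ and $\omega_2(g)\leq\max_jB_{\Sigma_j}(g)$.
\end{proof}

\section{The transform of a non-Clifford hypersurface}

In this section, $\Sigma\subset RP^n$ is a connected two-sided closed embedded minimal hypersurface that is not a Clifford hypersurface.

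\begin{proposition}\label{Prop: elliptic}
There is $c>0$ so that $\|\Sigma\|_{\mc T_l}\geq c\,l^{-1-m/2}$ for all sufficiently large even $l$.
\end{proposition}

The lift $\wti\Sigma\subset S^n$ is connected and real-analytic, and its unit normal satisfies $\nu(-x)=-\nu(x)$. Let $A=-d\nu$ be its shape operator. By the results of Cartan and M\"unzner (see \cite[Chapter 3]{CR}), the closed minimal hypersurfaces of $S^4$ and $S^6$ with constant principal curvatures are the equators, the Clifford hypersurfaces, and Cartan's cubic $\{\det=0\}\subset S^4$. The equators and the cubic are zero sets of odd functions, and their quotients are one-sided. Hence the principal curvatures of $\wti\Sigma$ are not all constant.

\subsection{Normal geodesics}
For $x\in\wti\Sigma$, let $\gamma_x(t):=\cos t\,x+\sin t\,\nu(x)$. Suppose $\gamma_x$ meets $\wti\Sigma$ orthogonally at time $t$. The tangent space there is again $T_x\wti\Sigma=\{x,\nu(x)\}^\perp$. We denote by $A_t$ the shape operator of $\wti\Sigma$ at $\gamma_x(t)$ with respect to $\gamma_x'(t)$.

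\begin{lemma}\label{Lem: geodesic}
There is $x\in\wti\Sigma$ so that one of the following holds:
\begin{itemize}
\item[(i)] $\gamma_x$ meets $\wti\Sigma$ orthogonally at no time in $(0,\pi)$, and $A_0\neq0$;
\item[(ii)] it does so at exactly one time $d\in(0,\pi)$, and $A_0,A_d$ are linearly independent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda_\pm:=\{(x,\pm\nu(x)):x\in\wti\Sigma\}$, and let $\phi_t$ be the geodesic flow of $S^n$. Note that $\phi_\pi\Lambda_+=\Lambda_+$.

\medskip\noindent{\bf Step 1.} {\it Generic return times.}
If $\gamma_x$ meets $\wti\Sigma$ orthogonally at time $t$, then $\cos t$ is a critical value of the analytic function $\langle x,x'\rangle$ on $\wti\Sigma\times\wti\Sigma$. Such a function on a compact manifold has finitely many critical values \cite{SS}. So only finitely many $t\in(0,\pi)$ occur. For each of them, the set of $x$ with $\phi_t(x,\nu(x))\in\Lambda_+\cup\Lambda_-$ is a closed analytic subset of $\wti\Sigma$. It is therefore nowhere dense or all of $\wti\Sigma$. Let $D\subset(0,\pi)$ be the set of times of the second kind. For $x$ in an open dense set $\mc O$, the times in $(0,\pi)$ at which $\gamma_x$ meets $\wti\Sigma$ orthogonally are exactly the elements of $D$.

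For $d\in D$, the flow $\phi_d$ maps $\Lambda_+$ diffeomorphically onto $\Lambda_+$ or $\Lambda_-$. Hence $x\mapsto\gamma_x(d)$ is a diffeomorphism of $\wti\Sigma$. Its differential is $\cos d-\sin d\,A$, and
\begin{equation}\label{Eq: parallel}
A_d=(\sin d+\cos d\,A)(\cos d-\sin d\,A)^{-1}.
\end{equation}
Set $P_x(t):=\det(\cos t-\sin t\,A)$. Then $P_x(d)\neq0$ and $\tr A_d=-P_x'(d)/P_x(d)$. By minimality, $P_x'$ vanishes on $D\cup\{0\}$ for every $x$.

\medskip\noindent{\bf Step 2.} {\it $D$ has at most one element.}
Otherwise, the finite group $\Gamma:=\{t\in\mb R/\pi\mb Z:\phi_t\Lambda_+=\Lambda_+\}$ has order $r\geq2$. Indeed, given two elements of $D$, one of them or their difference lies in $\Gamma$.

Write the principal curvatures as $\cot\theta_i$ with $\theta_i\in(0,\pi)$. The $\theta_i$ are the zeros of $P_x$, so they avoid $\Gamma=\{j\pi/r\}$. The number of $\theta_i$ in each interval $(j\pi/r,(j+1)\pi/r)$ is therefore independent of $x$. By \eqref{Eq: parallel}, the angles at $\gamma_x(\pi/r)$ are $\theta_i-\pi/r$ modulo $\pi$. So these $r$ numbers are equal, and $r$ divides $m$. As $m\in\{3,5\}$, we get $r=m$.

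Now $P_x'$ is a homogeneous form of degree $m$ in $(\cos t,\sin t)$ that vanishes at all $j\pi/m$. Hence it is a multiple of $\sin mt$. Since $P_x(0)=1$ and $P_x(\pi)=-1$, we obtain $P_x(t)=\cos mt$. The principal curvatures are then constant, a contradiction.

\medskip\noindent{\bf Step 3.} {\it Choice of the point.}
If $D=\emptyset$, choose $x\in\mc O$ with $A\neq0$. Suppose $D=\{d\}$, and suppose $A$ and $A_d$ are linearly dependent at a point where $A\neq0$. Then $A_d=\mu A$ for some $\mu\in\mb R$. By \eqref{Eq: parallel}, each principal curvature $\kappa$ solves
\[\sin d+\kappa\cos d=\mu\kappa(\cos d-\kappa\sin d),\]
which has at most two roots. As $\tr A=0$, the eigenvalues of $A$ are $b\sigma$ with multiplicity $a$ and $-a\sigma$ with multiplicity $b$, for some $\sigma\in\mb R$ and $a+b=m$. The equation $\tr A_d=0$ becomes
\[m(1+ab\sigma^2)\cos d+(a^2-b^2)\,\sigma\sin d=0.\]
Since $m$ is odd, $a\neq b$, so this equation has finitely many solutions $\sigma$.

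Thus $A$ and $A_d$ are independent unless the spectrum of $A$ lies in a fixed finite set. The spectrum is a continuous nonconstant function on the connected manifold $\wti\Sigma$. It therefore avoids this finite set on a nonempty open set, which meets $\mc O$.
\end{proof}

\subsection{Stationary phase}

\begin{proof}[Proof of Proposition \ref{Prop: elliptic}]
Choose coordinates on $\mb R^{n+1}=\mb R^2\times\mb R^m$ so that the geodesic in Lemma \ref{Lem: geodesic} is $\gamma(t)=(\cos t,\sin t,0)$. In \eqref{Eq: highest weight}, take $z=x_1+ix_2$ and $w=\eta\cdot y$. Here $y$ is the coordinate on $\mb R^m$, and $\eta\in\mb C^m$ is a unit vector with $\eta\cdot\eta=0$. Then $\|H_l\|_{L^2}\leq C$, so it suffices to bound
\[I_l(\eta):=\int_\Sigma H_l(\nu,\nu)=-2\,\Sigma(H_l)\]
from below for some $\eta$.

On $S^n$ we have $|z|\leq1$, with equality only on $\gamma$, where $d\log z=i\langle\gamma',\cdot\rangle$. By non-stationary phase \cite[Theorem 7.7.1]{Hor}, the integrand contributes $O(l^{-\infty})$ away from the points where $\gamma$ meets $\Sigma$ orthogonally.

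Near $\gamma(0)$, use $y$ as a coordinate on $\Sigma$, and set $B:=\mathrm{Id}-iA_0$. Then $x_2=\frac12A_0y\cdot y+O(|y|^3)$ and $\nu=(0,1,-A_0y)+O(|y|^2)$. Therefore
\[\log z=-\tfrac12By\cdot y+O(|y|^3),\qquad(z\,dw-w\,dz)(\nu)=-i\,\eta\cdot By+O(|y|^2).\]
Rescale $y$ by $l^{-1/2}$ and apply dominated convergence. The contribution of $\gamma(0)$ is $l^{-1-m/2}$ times
\[-\int_{\mb R^m}(\eta\cdot By)^2e^{-By\cdot y/2}\,dy+o(1)=-\alpha_0\,\eta\cdot B\eta+o(1)=i\alpha_0\,\eta\cdot A_0\eta+o(1),\]
where $\alpha_t:=(2\pi)^{m/2}\det(\mathrm{Id}-iA_t)^{-1/2}\neq0$. Since $H_l$ is homogeneous of degree $l$ in $z$, the contribution of $\gamma(d)$ has the same form with an extra factor $e^{ild}$. Hence
\[I_l(\eta)=i\,l^{-1-m/2}\big(\eta\cdot S_l\eta+o(1)\big),\qquad S_l:=\alpha_0A_0+e^{ild}\alpha_dA_d,\]
where the second term of $S_l$ is absent in case (i) of Lemma \ref{Lem: geodesic}.

The matrices $S_l$ are symmetric and trace-free. They are bounded away from zero, by Lemma \ref{Lem: geodesic}. A symmetric matrix $S$ with $\eta\cdot S\eta=0$ for all null vectors $\eta$ is scalar. So there is a finite set of unit null vectors on which $\max|\eta\cdot S\eta|\geq c|S|$ for all trace-free symmetric $S$. For every large $l$, one of them satisfies $|I_l(\eta)|\geq c'\,l^{-1-m/2}$.
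\end{proof}

\section{Proof of the local rigidity}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
By Lemma \ref{Lem: gauge}, we may assume $g=\bg+h$ with $h=f\bg+k$ and $k$ TT. We may also assume that $h$ is as small as we wish in $C^r$, for any fixed $r$, so that Propositions \ref{Prop: first width}, \ref{Prop: conformal}, and \ref{Prop: second width} apply. Set $\epsilon:=\|h\|_{C^1}$. All constants below are independent of $h$.

\medskip\noindent{\bf Step 1.} {\it Linear estimates.}
Since $\omega_1(g)\geq W_1$ and $\omega_2(g)\geq W_2$, Propositions \ref{Prop: first width} and \ref{Prop: second width} give
\[F_Vh\geq-C\epsilon^2\quad\text{on }G\]
for $V=\mc C$, and for $V=\Sigma_j$ with some $j\in\{1,\dots,N\}$. The volume constraint gives $|\int_Mf|\leq C\epsilon^2$. So these two transforms have mean $O(\epsilon^2)$, and hence $\|F_Vh\|_{L^1(G)}\leq C\epsilon^2$. By Lemma \ref{Lem: Schur},
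\begin{equation}\label{Eq: modes}
\max\{\|\mc C\|_E,\|\Sigma_j\|_E\}\,\|h_E\|_{L^2}\leq C\epsilon^2\dim E\qquad\text{for every }E.
\end{equation}

With $l_0$ as in Proposition \ref{Prop: conformal}, Proposition \ref{Prop: injective} now gives $\|f_{\leq l_0}\|_{L^2}\leq C\epsilon^2$.

The hypersurfaces $\Sigma_1,\dots,\Sigma_N$ have Morse index two, while minimal Clifford hypersurfaces have index one \cite{dCRR}. So Proposition \ref{Prop: elliptic} applies to each of them. We use it for large $l$, and Proposition \ref{Prop: injective} for the finitely many remaining $l$. Then \eqref{Eq: modes} gives $\|k_{\mc T_l}\|_{L^2}\leq Cl^{1+3m/2}\epsilon^2$ for all $l$. Hence, with $s:=2+3m/2$,
\[\|k\|_{H^{-s}}\leq C\epsilon^2.\]

\medskip\noindent{\bf Step 2.} {\it Interpolation.}
Fix $r$ so large that, by Sobolev embedding and interpolation,
\[\|u\|_{C^1}\leq C\|u\|_{H^{-s}}^{9/10}\,\|u\|_{H^r}^{1/10}\]
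for every smooth symmetric $2$-tensor $u$. Since $\|h\|_{H^r}$ is bounded, we obtain
\[\|k\|_{C^1}\leq C\epsilon^{9/5}\qquad\text{and}\qquad\epsilon\leq C\|h\|_{L^2}^{9/10}.\]
Combining these with Proposition \ref{Prop: conformal},
\[\|h\|_{L^2}^2\leq C\big(\|f\|_{L^2}^2+\|k\|_{C^1}^2\big)\leq C\epsilon^{14/5}\leq C\|h\|_{L^2}^{63/25}.\]
As $63/25>2$, this forces $h=0$ once $\mc U$ is small enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMN} L. Ambrozio, F. C. Marques, and A. Neves, \emph{Rigidity theorems for the area widths of Riemannian manifolds}, arXiv:2408.14375.

\bibitem{AM} L. Ambrozio and R. Montezuma, \emph{On the min-max width of unit volume three-spheres}, J. Differential Geom. 126 (2024).

\bibitem{Bou} M. Boucetta, \emph{Spectra and symmetric eigentensors of the Lichnerowicz Laplacian on $S^n$}, Osaka J. Math. 46 (2009), 235--254.

\bibitem{dCRR} M. do Carmo, M. Ritor\'e, and A. Ros, \emph{Compact minimal hypersurfaces with index one in the real projective space}, Comment. Math. Helv. 75 (2000), 247--254.

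\bibitem{CR} T. E. Cecil and P. J. Ryan, \emph{Geometry of hypersurfaces}, Springer, 2015.

\bibitem{Che} S. Chen, \emph{Index of minimal hypersurfaces in real projective spaces}, arXiv:2301.02932.

\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. 137 (2023), 245--342.

\bibitem{Gro} M. Gromov, \emph{Dimension, non-linear spectra and width}, Geometric aspects of functional analysis (1986/87), Lecture Notes in Math. 1317, Springer, 1988, 132--184.

\bibitem{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. (2) 190 (2019), 321--344.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{LMN} Y. Liokumovich, F. C. Marques, and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. (2) 187 (2018), 933--961.

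\bibitem{MN16} F. C. Marques and A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016), 463--511.

\bibitem{MN17} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017), 577--616.

\bibitem{MN21} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces}, Adv. Math. 378 (2021), 107527.

\bibitem{MNS} F. C. Marques, A. Neves, and A. Sun, \emph{Rigidity and non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376.

\bibitem{Mar} G. Martins, \emph{Topological and spectral rigidity of hypersurface Zoll manifolds}, arXiv:2609.20689.

\bibitem{MK} J. Marx-Kuo, \emph{The isospectral problem for $p$-widths: an application of Zoll metrics}, C. R. Math. Acad. Sci. Paris 363 (2025), 565--570.

\bibitem{Pit} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Mathematical Notes 27, Princeton University Press, 1981.

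\bibitem{RL} A. Ram\'irez Luna, \emph{Compact minimal hypersurfaces of index one and the width of real projective spaces}, arXiv:1902.08221.

\bibitem{SS} J. Sou\v cek and V. Sou\v cek, \emph{Morse--Sard theorem for real-analytic functions}, Comment. Math. Univ. Carolinae 13 (1972), 45--51.

\bibitem{Wan} T. Wang, \emph{Rigidity of projective area widths and a weighted Crofton formula on $RP^3$}, arXiv:2609.28310.

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. (2) 179 (2014), 843--1007.

\end{thebibliography}

\end{document}
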